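\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\allowdisplaybreaks[4]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pO}{\partial\Omega}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wn}{w^{\rm near}}
\newcommand{\wf}{w^{\rm far}}
\newcommand{\n}[1]{{\|#1\|}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Stationary Navier--Stokes equations with large boundary data]
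{Stationary Navier--Stokes equations on half spaces and bounded domains with arbitrarily large boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for the stationary Navier--Stokes equations on $\R^n_+$ and on smooth bounded domains, $n\geq3$. The boundary data need not be small or symmetric, and their fluxes through the individual boundary components are arbitrary.
For every smooth compactly supported datum, we construct infinitely many very weak solutions in $L^2$ that are smooth in the whole open domain. They are classical up to the boundary outside a compact set of zero $(n-2)$-dimensional measure, obey a scaling critical bound, and decay at the optimal rate.
We also show that the problem becomes classically solvable after a change of the tangential datum that is arbitrarily small in $L^1$.
The proof starts from a potential flow and removes its slip step by step. It rests on the fact that, at cubic order, a suitable small moving patch of the wall drags more fluid than the Stokes equations predict.
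\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $n\geq3$, and let $\Omega$ be either the half space $\R^n_+=\{(x',x_n)\,;\,x'\in\R^{n-1},\ x_n>0\}$ or a bounded domain whose boundary is smooth but possibly disconnected. Our subject is the stationary Navier--Stokes system
\begin{equation}\label{eq:NS}
\begin{cases}
-\Delta u+(u\cdot\nabla)u+\nabla p=\div F, & x\in\Omega,\\
\div u=0, & x\in\Omega,\\
u=a, & x\in\pO.
\end{cases}
\end{equation}
The velocity $u$ and the pressure $p$ are unknown, while the boundary datum $a$ and the tensor $F$ are given, and $(\div F)_j=\sum_l\partial_lF_{jl}$. Our goal is to solve \eqref{eq:NS}, with no restriction on the size of $a$, by flows that are smooth in $\Omega$. The main case is $F=0$.

For small data on the half space, the theory is satisfactory. Fujii \cite{Fuj-23} proved well-posedness in scaling critical Besov spaces. Kang--Miura--Tsai \cite{KMT} showed that flows driven by small localized forces decay like $|x|^{1-n}$, and they identified the leading term. For large data, one meets three well-known difficulties.

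The first is Leray's flux problem. In a bounded domain, the only evident necessary condition is that the total flux of $a$ vanish. Leray \cite{Ler} proved existence when the flux through each boundary component vanishes, and small fluxes can also be treated; see \cite{Gal}. Korobkov--Pileckas--Russo \cite{KPR} removed the restriction for plane and axially symmetric flows, and Zhang \cite{Zhang} considered Lipschitz domains in these two classes. Fujita--Morimoto \cite{FM} treated data close to the trace of a potential flow, apart from exceptional amplitudes. The general three-dimensional problem is open, and the theory of very weak solutions \cite{MP,GSS} does not cover it.
The second difficulty is decay: large solutions in $\R^3_+$ are not known to decay even at the critical rate $|x|^{-1}$.
The third is regularity for $n\geq5$. Frehse--R\r{u}\v{z}i\v{c}ka obtained solutions of the homogeneous Dirichlet problem that are regular in the interior for $n=5,6$; see \cite{FR}. At the boundary, even self-similar singularities have not been excluded; see \v{S}ver\'ak \cite{Sve}.

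On the other hand, weak notions of solution are known to be flexible. Nontrivial unforced stationary solutions in $L^2$ were constructed by Luo \cite{Luo} for $n\geq4$ and by Zhao \cite{Zhao} for $n=3$. Fujii \cite{Fuj-26} and Cheskidov--Hou \cite{CH} found such solutions in Besov spaces of negative order. These constructions add finer and finer oscillations inside the fluid, and the resulting flows are not smooth there.

We show that all three difficulties can be overcome at the price of a boundary set of zero $(n-2)$-dimensional measure. For $n=3$, this is a set of zero length. No irregularity occurs inside the fluid, and every step of the construction is an exact classical solution. We do not obtain a finite Dirichlet integral in the limit, so Leray's problem in the class $H^1$ is not settled here. We do prove that it is solvable for an $L^1$-dense set of data with any prescribed normal component.

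Let us describe the method. Every normal datum is attained by a potential flow, which solves the unforced equations whatever its size. The error is then a tangential field $g$, which we call the slip. Now let $W$ be the flow in $\R^n_+$ driven by a small, compactly supported tangential datum $b$. Seen from afar, $W$ is the Stokes flow whose boundary value is a Dirac mass of strength
\begin{equation}\label{eq:beta}
\beta=\int_{\R^{n-1}}b\,dx'+\int_{\R^n_+}W'W_n\,dx,\qquad W'=(W_1,\dots,W_{n-1},0).
\end{equation}
The key point is that $b$ can be chosen so that
\[
|\beta|>\n{b}_{L^1}.
\]
We replace $g$ by a sparse array of rescaled and rotated copies of $b$ whose strengths add up to $g$. The flow hardly changes away from the wall, but the $L^1$ norm of the slip drops by a definite factor. By repeating this operation we remove the slip altogether.

Several ingredients come from earlier work. The last integral in \eqref{eq:beta} appears in the asymptotics of \cite{KMT}. In the half plane, the analogue of $\beta$ is the asymmetry of Guillod--Wittwer \cite{GW}, who observed that it is not conserved. The role of the third iterate in plane problems is noted in \cite{Sve}. The relation between the size and the spacing of our patches is the critical one of homogenization theory \cite{CM}. Potential flows serve as reference states in \cite{FM} and in control theory \cite{Cor}. Passing an error to ever finer scales is the principle of convex integration, and Coiculescu--Palasek \cite{CP} used it to build smooth nonstationary flows from rough initial data.

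The letters $C$ and $c$ stand for positive constants whose values may change from line to line. Section \ref{sec:main} contains the notation and the main theorems. Section \ref{sec:lin} treats the linearized problem and computes the cubic term in \eqref{eq:beta}. The iteration is carried out in Section \ref{sec:pf}.

\section{Main results}\label{sec:main}
We may assume that $0\in\pO$. We write $\nu$ for the \emph{inner} unit normal, $d(x):=\dist(x,\pO)$ and $\jb{x}:=1+|x|$. The $s$-dimensional Hausdorff measure is denoted by $\mathcal H^s$. A \emph{surface ball} is a set $\pO\cap B(\xi,r)$ with $\xi\in\pO$. For a relatively open set $O\subset\pO$, we put
\[
\cT(O):=\{g\in C_c^\infty(O;\R^n)\ ;\ g\cdot\nu=0\}.
\]
A datum $a$ is \emph{admissible} if $a\in C_c^\infty(\pO;\R^n)$ and, when $\Omega$ is bounded, $\int_{\pO}a\cdot\nu\,dS=0$.

A \emph{classical solution} of \eqref{eq:NS} is a solution $u\in C^\infty(\bO)$ with $|u(x)|\leq C\jb{x}^{1-n}$. A \emph{very weak solution} is a field $u\in L^2(\Omega)$ such that
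\begin{equation}\label{eq:vw}
\begin{aligned}
\int_\Omega\big(u\cdot\Delta\varphi+(u\otimes u-F):\nabla\varphi\big)\,dx&=-\int_{\pO}a\cdot\partial_\nu\varphi\,dS,\\
\int_\Omega u\cdot\nabla\psi\,dx&=-\int_{\pO}\psi\,a\cdot\nu\,dS
\end{aligned}
\end{equation}
for all $\psi\in C_c^\infty(\bO)$ and all solenoidal $\varphi\in C_c^\infty(\bO;\R^n)$ vanishing on $\pO$. Here $(\nabla\varphi)_{jl}=\partial_l\varphi_j$.

Our first theorem gives solvability for all admissible data.

\begin{thm}\label{thm:1}
Let $n\geq3$ and let $a$ be admissible. There is $\delta_0=\delta_0(\Omega,a)>0$ with the following property. If $F\in C_c^\infty(\bO)$ satisfies $\n{\jb{x}^nF}_{L^{2n}}\leq\delta_0$, in particular if $F=0$, then \eqref{eq:NS} has infinitely many very weak solutions $u\in L^2(\Omega)\cap C^\infty(\Omega)$ such that:
\begin{enumerate}[\rm(i)]
\item there is a compact set $\Sigma\subset\pO$ with $\mathcal H^{n-2}(\Sigma)=0$ for which $u\in C^\infty(\bO\setminus\Sigma)$ and $u=a$ on $\pO\setminus\Sigma$;
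\item $u(\cdot+t\nu)\to a$ in $L^1_{\rm loc}(\pO)$ as $t\downarrow0$;
\item $d(x)|u(x)|$ is bounded and tends to $0$ uniformly as $d(x)\to0$;
\item if $\Omega=\R^n_+$, then $u(x)=O(|x|^{1-n})$ as $|x|\to\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
A few comments are in order.
\begin{enumerate}
\item On $\R^n_+$, the norm $\sup x_n|u(x)|$ in (iii) is invariant under $u\mapsto\lambda u(\lambda\,\cdot)$. The rate in (iv) is that of the Poisson kernel of the Stokes system. It cannot be improved when $\int a_n\,dx'\neq0$.
\item For $a=0$ and $F=0$, the only classical solution is zero, by the energy identity. The theorem nevertheless yields nonzero smooth flows of finite kinetic energy that satisfy the no-slip condition in the sense of \eqref{eq:vw}, (i) and (ii). Thus the uniqueness proved in \cite{Fuj-23} fails in this larger class, and in general $\Sigma$ cannot be removed.
\item For $F=0$, the proof shows that $u$ can be taken arbitrarily close, in the norm $\sup d|\cdot|$, to the potential flow with normal component $a\cdot\nu$.
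\end{enumerate}
\end{rem}

The second theorem concerns solutions with no singularity at all.

\begin{thm}\label{thm:2}
Let $a$ and $F$ be as in Theorem \ref{thm:1}, and let $\eta>0$. There is $g\in\cT(\pO)$, supported in finitely many surface balls of radii $r_j$, such that
\[
\n{g}_{L^1(\pO)}+\sum_jr_j^{n-2}<\eta
\]
and \eqref{eq:NS} with the datum $a+g$ has a classical solution.
\end{thm}

Finally, the tangential datum may be much rougher than the scaling critical class $L^{n-1}(\pO)$.

\begin{thm}\label{thm:3}
Let $a$ and $F$ be as in Theorem \ref{thm:1}, and let $h\in L^1(\pO;\R^n)$ satisfy $h\cdot\nu=0$. Then \eqref{eq:NS} with the datum $a+h$ has infinitely many very weak solutions in $L^2(\Omega)\cap C^\infty(\Omega)$.
\end{thm}

\section{Linear analysis}\label{sec:lin}
We use three known facts on the Stokes system with the Dirichlet condition.
\begin{enumerate}[({S}1)]
\item The Green tensor $G(x,y)=G(y,x)^{\sf T}$ is smooth on $\bO\times\bO$ off the diagonal, and
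\[
|\partial_x^\alpha\partial_y^{\alpha'}G(x,y)|\leq C_{\alpha,\alpha'}|x-y|^{2-n-|\alpha|-|\alpha'|}.
\]
See \cite{Sol} for bounded domains and \cite[Section 2]{KMT} for $\R^n_+$.
\item A solution in $\R^n_+$ with zero force and zero boundary value vanishes if it is $o(|x|)$ at infinity; see \cite{Kang} and \cite[Section 3]{KMT}.
\item The local $L^q$ regularity theory, $1<q<\infty$, holds in the interior and up to the boundary; see \cite[Chapter IV]{Gal} and \cite{Kang}. In particular, bounded weak solutions of \eqref{eq:NS} with smooth data are smooth. Their $C^m$ norms on $\Omega\cap B(x,r)$ are controlled by their supremum, the data and the geometry in $B(x,2r)$.
\end{enumerate}

For admissible $b$, let $\cP[b]$ be the decaying Stokes flow with boundary value $b$. It is smooth and $O(\jb{x}^{1-n})$. We also set
\[
\cG[H]_i(x):=\sum_{j,l}\int_\Omega\partial_{y_l}G_{ij}(x,y)H_{jl}(y)\,dy,
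\]
which is the Stokes flow with force $-\div H$ and zero boundary value. Since $G$ vanishes when either argument lies on $\pO$, (S1) gives $|G(x,y)|\leq Cd(y)|x-y|^{1-n}$ and
\begin{equation}\label{eq:G}
|\nabla_yG(x,y)|\leq C\min\Big\{1,\frac{d(x)}{|x-y|}\Big\}|x-y|^{1-n}.
\end{equation}
For $\xi\in\pO$, let $K(x,\xi):=\partial_{\nu_y}G(x,\xi)$. The rows of $G(x,\cdot)$ are solenoidal and vanish on $\pO$. Hence
\begin{equation}\label{eq:K}
\partial_{y_l}G_{ij}(x,\xi)=K_{ij}(x,\xi)\nu_l(\xi),\qquad K(x,\xi)\nu(\xi)=0.
\end{equation}
For tangential data, the pressure drops out of Green's formula, and
\begin{equation}\label{eq:P}
\cP[g](x)=\int_{\pO}K(x,\xi)g(\xi)\,dS(\xi)\qquad(g\cdot\nu=0).
\end{equation}
We use \eqref{eq:P} also for decaying $g$ without compact support.

Put $\gamma:=n-\frac98$ and
\[
\n{v}_X:=\sup_{x}\,\jb{x}^\gamma|v(x)|,\qquad\n{H}_Y:=\n{\jb{x}^nH}_{L^{2n}(\Omega)}.
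\]
Let $X$ be the space of continuous vector fields on $\bO$ with finite $X$-norm, and let $Y$ be the space of measurable tensors with finite $Y$-norm. We write
\[
u\odot v:=u\otimes v+v\otimes u,\qquad L_uv:=\cG[u\odot v].
\]

\begin{lemm}\label{lemm:basic}
The following statements hold.
\begin{enumerate}[\rm(1)]
\item $|\cG[H](x)|\leq C\n{H}_Y\jb{x}^{1-n}$, and $\cG:Y\to X$ is compact.
\item $\n{u\otimes v}_Y\leq C\n{u}_X\n{v}_X$. If measurable functions $u_\delta$ are bounded in the $X$-norm and tend to $0$ pointwise in $\Omega$, then $\n{\jb{x}^{-\gamma}u_\delta}_Y\to0$.
\item $\n{\cP[g]}_X\leq C\sup_\xi\jb{\xi}^\gamma|g(\xi)|$ for smooth tangential $g$.
\end{enumerate}
\end{lemm}
\begin{proof}
The region $|x-y|\geq\jb{x}/2$ contributes at most $C\jb{x}^{1-n}\n{H}_{L^1}$ to $\cG[H](x)$, and $Y\subset L^1$. By H\"older's inequality, the remaining region contributes at most $C\jb{x}^{\frac12-n}\n{H}_Y$. By (S1), the map $x\mapsto\jb{\cdot}^{-n}\nabla_yG(x,\cdot)$ is continuous from $\bO$ to $L^{2n/(2n-1)}(\Omega)$. As $\gamma<n-1$, the Arzel\`a--Ascoli theorem gives (1).

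Assertion (2) follows from $\jb{x}^{n-2\gamma}\leq\jb{x}^{-3/4}\in L^{2n}$ and dominated convergence.

For (3), we use $|K(x,\xi)|\leq Cd(x)|x-\xi|^{-n}$. On the region $|\xi|\geq|x|/2$, this kernel has bounded integral. On the complement, it is at most $C|x|^{1-n}$, and we use $\gamma<n-1$.
\end{proof}

Let $b$ be admissible and $F\in C_c^\infty(\bO)$. By Lemma \ref{lemm:basic}, (S2) and (S3), the classical solutions with the datum $b$ are exactly the solutions $u\in X$ of
\begin{equation}\label{eq:int}
u=\cP[b]+\cG[u\otimes u-F].
\end{equation}
For $u\in X$, the linearized operator $I-L_u$ has closed range of finite codimension. It need not be onto when $u$ is large. We say that $u$ is \emph{controllable from} $O\subset\pO$ if
\[
(I-L_u)X+\cP[\cT(O)]=X.
\]

\begin{lemm}\label{lemm:pot}
Let $u\in X\cap C^\infty(\bO)$ be the gradient of a harmonic function. Then $u$ is controllable from $\pO$.
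\end{lemm}
\begin{proof}
The subspace in question is closed, since it contains a closed subspace of finite codimension. Let $\Lambda\in X^*$ annihilate it. We have to show that $\Lambda=0$.

There is a tensor $S$ with $\jb{x}^{-n}S\in L^{2n/(2n-1)}$ such that $\Lambda\cG[H]=\int S:H\,dx$ for all $H\in Y$. Since $\Lambda=\Lambda L_u$, we have
\[
\Lambda v=\int_\Omega f\cdot v\,dx,\qquad f:=(S+S^{\sf T})u,\qquad\jb{x}^{-\gamma}f\in L^1.
\]
Put $z(y):=\int G(y,x)f(x)\,dx$. Fubini's theorem applied to $\Lambda\cG[H]$ shows that $S=\nabla z$. Because $\nabla u$ is symmetric,
\[
f=(u\cdot\nabla)z-(z\cdot\nabla)u+\nabla(u\cdot z).
\]
Hence $z$ is solenoidal, vanishes on $\pO$, and satisfies
\begin{equation}\label{eq:adj}
\nabla\pi=\div T,\qquad T:=\nabla z+z\otimes u-u\otimes z,
\end{equation}
for some $\pi$. By (S3), $z$ and $\pi$ are smooth on $\bO$.

By \eqref{eq:P}, $0=\Lambda\cP[g]=\int_{\pO}\partial_\nu z\cdot g\,dS$ for all $g\in\cT(\pO)$. Together with $\div z=0$, this gives $\nabla z=0$ on $\pO$. We extend $z$ and $T$ by zero. Then $z\in C^{1,1}_{\rm loc}(\R^n)$, and
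\[
\mathbf 1_\Omega\nabla\pi=\div T,\qquad\div\div T=0\qquad\text{in }\R^n.
\]
Thus $\pi$ is harmonic in $\Omega$ and $\partial_\nu\pi=0$. If $\Omega$ is bounded, it follows that $\nabla\pi=0$.

If $\Omega=\R^n_+$, the even extension of $\pi$ is an entire harmonic function. On the cube $Q_R=(-R,R)^n$ with $R\geq1$, H\"older's inequality gives $\int_{Q_R}|\nabla z|\leq CR^{n+\frac12}$. The same bound holds for $\int_{Q_R}|z||u|$, because $|z(x)|\leq\int_0^{x_n}|\nabla z(x',t)|\,dt$ and $\int_0^\infty|u|\,dx_n\leq C$. The mean value property, with a radial mollifier of radius $R\geq\jb{x}$, yields
\[
|\nabla\pi(x)|\leq CR^{-n-1}\int_{Q_{2R}}|T|\leq CR^{-\frac12}.
\]
Again $\nabla\pi=0$.

Now \eqref{eq:adj} shows that $|\Delta z|\leq C(|z|+|\nabla z|)$ locally in $\R^n$, and $z$ vanishes on an open set. Unique continuation for this inequality \cite{Aro} gives $z=0$. Hence $f=0$ and $\Lambda=0$.
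\end{proof}

We next compute the quadratic and cubic terms of \eqref{eq:beta}. The whole construction depends on the sign found here.

\begin{lemm}\label{lemm:sign}
Let $\Omega=\R^n_+$. There is a nonnegative $\phi\in C_c^\infty(\{|x'|<1\})$ with $\int\phi\,dx'=1$ such that $V:=\cP[\phi e_1]$ and $U:=\cG[V\otimes V]$ satisfy
\[
\int_{\R^n_+}V_1V_n\,dx=0,\qquad J:=\int_{\R^n_+}(V_nU_1+V_1U_n)\,dx>0.
\]
\end{lemm}
\begin{proof}
\emph{Step 1. Explicit formulas.}
Write $x'=(x_1,x'')$, and let $k=(k_1,k'')$ be the dual variable, with $\widehat\phi(k)=\int e^{-ik\cdot x'}\phi\,dx'$. Put
\[
t:=x_n|k|,\qquad s:=\frac{ik_1}{|k|},\qquad\zeta:=\Big(\frac{ik}{|k|},-1\Big).
\]
Then $\widehat V=e^{-t}(e_1+ts\zeta)\widehat\phi$. The multiplier of $V_1$ is real and that of $V_n$ is imaginary. Hence $\int V_1V_n\,dx'=0$ for every $x_n$.

The field $f:=V_ne_1+V_1e_n$ satisfies $\widehat f=e^{-t}\big(-ts\,e_1+(1+ts^2)e_n\big)\widehat\phi$. Define $Z$ by
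\[
\widehat Z=|k|^{-2}e^{-t}(A_1e_1+A_2e_n+A_3\zeta)\widehat\phi,
\]
where
\[
A_1=-\frac s4(t+t^2),\qquad A_2=\frac t4,\qquad
A_3=\frac14\Big(t-\frac{t^2}2-s^2\Big(\frac{t^2}2+\frac{t^3}3\Big)\Big).
\]
Let $D:=2\partial_t-\partial_t^2$ and $q:=-DA_3$. One checks that
\[
DA_1=-ts,\qquad DA_2+\partial_tq=1+ts^2,\qquad sA_1+\partial_tA_2-A_2-\partial_tA_3=0.
\]
These identities say that $Z$ is a Stokes flow with force $f$, whose pressure has the transform $|k|^{-1}e^{-t}q\widehat\phi$. Moreover, $Z$ is bounded and vanishes on the boundary.

The field $\int G(\cdot,x)f(x)\,dx$ solves the same problem, and by (S1) its gradient tends to zero at infinity. By (S2), it equals $Z$. Fubini's theorem therefore gives
\[
J=\int_{\R^n_+}f\cdot U\,dx=\int_{\R^n_+}V\otimes V:\nabla Z\,dx.
\]

Call a function \emph{elementary} if its transform is $e^{-t}P(t,k/|k|)\widehat\phi$ for a fixed polynomial $P$. The components of $V$ are elementary. Since $-se_1+e_n+\zeta=(0,ik''/|k|,0)$, we have
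\[
\partial_lZ_j=x_nN_{jl}+\delta_{ln}S_j,\qquad
\widehat S=\frac{e^{-t}}{4|k|^2}(0,ik'',0)\,\widehat\phi,
\]
with elementary $N_{jl}$. Consequently,
\begin{equation}\label{eq:J}
\begin{gathered}
J=\int_0^\infty I(x_n)\,dx_n+\int_{\R^n_+}V_n\,V''\cdot S''\,dx,\\
I(x_n):=x_n\int_{\R^{n-1}}V\otimes V:N\,dx'.
\end{gathered}
\end{equation}

\emph{Step 2. A thin patch.}
Fix nonnegative smooth functions $\phi_1(x_1)$ and $\phi_2(x'')$ of integral one, supported in the balls of radius $1/2$ about the origin. For $0<\sigma<1$, take
\[
\phi(x')=\sigma^{-1}\phi_1(x_1/\sigma)\,\phi_2(x'').
\]
We estimate norms in $L^3(\R^{n-1})$ by the $L^{3/2}$ norms of the transforms. With constants independent of $\sigma$, every elementary function has norm at most
\[
C\min\{(x_n+\sigma)^{-2/3},x_n^{-4/3}\}.
\]
Since $|\widehat{V''}|\leq x_n|k''|e^{-t}|\widehat\phi|$, we also have $\n{V''}_{L^3}\leq Cx_n^{1/3}$. Finally, $\n{S}_{L^3}\leq C$, because $\int_\R(|k''|/|k|^2)^{3/2}dk_1=C|k''|^{-1/2}$ is locally integrable on $\R^{n-2}$.

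It follows that the last integral in the formula for $J$ is $O(1)$, that $x_nI(x_n)$ is bounded, and that
\begin{equation}\label{eq:J2}
J=\int_\sigma^1I(x_n)\,dx_n+O(1).
\end{equation}

\emph{Step 3. The plane limit.}
Let $E$ be an elementary function with multiplier $m(x_nk)$. The function $x'\mapsto x_nE(x_nx_1,x'',x_n)$ has the transform
\[
m(k_1,x_nk'')\,\widehat{\phi_1}(\sigma k_1/x_n)\,\widehat{\phi_2}(k'').
\]
As $x_n\to0$ and $\sigma/x_n\to0$, this converges in $L^{3/2}$ to $m(k_1,0)\widehat{\phi_2}(k'')$. In the same limit, therefore,
\[
x_nI(x_n)\longrightarrow\kappa\int\phi_2^3\,dx'',\qquad
\kappa:=\int_\R(V^*\otimes V^*:\nabla Z^*)(x_1,1)\,dx_1.
\]
Here $V^*$ and $Z^*$ are the plane fields obtained by putting $k''=0$ and $\widehat\phi=1$ in Step 1.

In the plane, $s^2=-1$ and $\zeta=se_1-e_n$. Both fields have the form $(\partial_n\psi,-\partial_1\psi)$, with $\widehat\psi=x_ne^{-t}$ and $\widehat\psi=-\frac{s}{12}x_n^3e^{-t}$, respectively. In polar coordinates $(x_1,x_n)=r(\cos\theta,\sin\theta)$, these stream functions are
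\[
\frac{\sin^2\theta}{\pi}\qquad\text{and}\qquad\frac{r^2\sin^3\theta\cos\theta}{12\pi}.
\]
Thus $V^*=\frac{\sin2\theta}{\pi r}e_r$ and $\partial_r(Z^*\cdot e_r)=\frac{\cos2\theta-\cos4\theta}{24\pi}$. On the line $x_n=1$ we have $r^{-2}dx_1=|d\theta|$. Hence
\[
\kappa=\frac1{24\pi^3}\int_0^\pi\sin^22\theta\,(\cos2\theta-\cos4\theta)\,d\theta=\frac1{96\pi^2}.
\]
By \eqref{eq:J2}, $J/\log(1/\sigma)\to\kappa\int\phi_2^3\,dx''>0$ as $\sigma\to0$. It suffices to fix a small $\sigma$.
\end{proof}

\section{Proofs of main theorems}\label{sec:pf}
We prepare three lemmas, which provide the building blocks, the iteration step and the starting point.

Fix $\phi$ from Lemma \ref{lemm:sign}. Let $\xi\in\pO$, let $R$ be an orthogonal matrix with $Re_n=\nu(\xi)$, and let $\ep,\ell>0$ be small. Denote by $\Pi(x)$ the orthogonal projection onto the tangent space at $x\in\pO$. The \emph{patch} with these parameters is the tangential field
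\[
b(x):=\frac\ep\ell\,\phi\Big(\frac{(R^{\sf T}(x-\xi))'}{\ell}\Big)\Pi(x)Re_1,\qquad x\in\pO\cap B(\xi,2\ell),
\]
extended by zero. For small $\ell$, it belongs to $\cT(\pO\cap B(\xi,2\ell))$. As $\ell\to0$,
\begin{equation}\label{eq:mass}
\ell^{2-n}\n{b}_{L^1}\to\ep,\qquad\ell^{2-n}\int_{\pO}b\,dS-\ep Re_1\to0,
\end{equation}
uniformly in $\xi$ and $R$.

\begin{lemm}\label{lemm:patch}
There are positive constants $\ep_*,\ell_*,c_0,C$, depending only on $\Omega$, with the following properties. For $0<\ep\leq\ep_*$ and $0<\ell\leq\ell_*$, the equation $w=\cP[b]+\cG[w\otimes w]$ has a solution $w\in X$ with
\begin{equation}\label{eq:w}
|w(x)|\leq C\ep\,\mu(x),\qquad\mu(x):=\frac{\ell^{n-2}(d(x)+\ell)}{(\ell+|x-\xi|)^n}.
\end{equation}
Moreover, there is a vector $\beta=\beta(\ep)$, orthogonal to $e_n$, such that
\begin{equation}\label{eq:gain}
\ep\leq(1-c_0\ep^2)|\beta|
\end{equation}
and, for fixed $\ep$ and $\tau>0$,
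\begin{equation}\label{eq:far}
\ell^{2-n}w(x)-K(x,\xi)R\beta\to0\qquad\text{as }\ell\to0,
\end{equation}
uniformly in $\xi$, $R$ and $x\in\bO\setminus B(\xi,\tau)$.
\end{lemm}
\begin{proof}
By \eqref{eq:G} and \eqref{eq:P}, $|\cP[b]|\leq C\ep\mu$. We claim that
\[
\int_\Omega|\nabla_yG(x,y)|\,\mu(y)^2\,dy\leq C\mu(x).
\]
Since \eqref{eq:G} is scale invariant, we may take $\ell=1$ and $\xi=0$. Then $\mu(y)^2\leq\jb{y}^{2-2n}$, which is integrable because $n\geq3$. The claim is clear for $|x|\leq1$. For $|x|>1$, the region $|x-y|\geq|x|/2$ contributes at most $Cd(x)|x|^{-n}$. The remaining region contributes at most
\[
C|x|^{2-2n}\int_0^{|x|}\min\Big\{1,\frac{d(x)}r\Big\}dr\leq C|x|^{\frac52-2n}d(x)^{\frac12}\leq C\mu(x).
\]
The contraction principle now gives $w$ and \eqref{eq:w}.

Let $W$ be this solution in the case $\Omega=\R^n_+$, $\xi=0$, $R=I$, $\ell=1$, and define $\beta$ by \eqref{eq:beta}. In the notation of Lemma \ref{lemm:sign},
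\[
W=\ep V+\ep^2U+O(\ep^3\jb{x}^{1-n}).
\]
Hence $\beta_1=\ep+J\ep^3+O(\ep^4)$, and \eqref{eq:gain} follows.

For general $\Omega$, take any sequence of patches with $\ell\to0$, and consider the fields $\ell R^{\sf T}w(\xi+\ell Rx)$. Their domains and boundary values converge smoothly on compact sets to $\R^n_+$ and $\ep\phi e_1$. By \eqref{eq:w} and (S3), a subsequence converges to a solution in $\R^n_+$ bounded by $C\ep\jb{x}^{1-n}$. Small solutions of \eqref{eq:int} are unique, so the limit is $W$ if $\ep_*$ is small. Dominated convergence gives
\begin{equation}\label{eq:stress}
\ell^{2-n}\int_{\Omega\cap B(\xi,\sqrt\ell)}w\otimes w\,dy-R\Big(\int_{\R^n_+}W\otimes W\,dy\Big)R^{\sf T}\to0.
\end{equation}

Let $|x-\xi|\geq\tau$. By \eqref{eq:w}, the region $|y-\xi|\geq\sqrt\ell$ contributes $O(\ell^{\frac32(n-2)})$ to $\cG[w\otimes w](x)$. In the remaining region, and in $\cP[b](x)$, we freeze the kernel at $\xi$. By (S1), the error is $O(\ell^{n-\frac32})$. Now \eqref{eq:K}, \eqref{eq:mass} and \eqref{eq:stress} give \eqref{eq:far}.
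\end{proof}

We shall use the following consequence of the Neumann series and the contraction principle.
\begin{enumerate}
\item[(C)] Let $E\subset\cT(\pO)$ be a finite-dimensional normed space, and let a bounded operator $\mathcal A:X\times E\to X$ have a right inverse of norm at most $M$. Then every operator within distance $1/(2M)$ of $\mathcal A$ has a right inverse of norm at most $2M$. Moreover, if $\n{f}_X\leq cM^{-2}$, then $\mathcal A(v,e)=f+\cG[v\otimes v]$ has a solution with $\n{(v,e)}\leq2M\n{f}_X$.
\end{enumerate}

Let $a$ and $F$ be given. We call $(u,g,O)$ a \emph{slipping solution} if
\begin{itemize}
\item $O\subset\pO$ is bounded and relatively open, and $g\in\cT(O)$;
\item $u$ is a classical solution with the datum $a+g$;
\item $u$ is controllable from $O$.
\end{itemize}
Fix $t_0>0$ smaller than the width of a tubular neighborhood of $\pO$. For a compact set $\Gamma\subset\pO$, put
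\[
[z]_\Gamma:=\sup_{0<t<t_0}\int_\Gamma|z(\xi+t\nu(\xi))|\,dS(\xi).
\]

\begin{lemm}\label{lemm:step}
After decreasing $\ep_*$, there is $C_0=C_0(\Omega)$ with the following property. Let $(u,g,O)$ be a slipping solution, $0<\ep\leq\ep_*$, $\eta>0$, and let $\Gamma\subset\pO$ be compact. Then there is a slipping solution $(u+z,\widetilde g,\widetilde O)$ with $\widetilde O\subset O$ such that:
\begin{enumerate}[\rm(a)]
\item $\n{\widetilde g}_{L^1}\leq(1-c_0\ep^2)\n{g}_{L^1}+\eta$;
\item $\widetilde O$ is a finite union of surface balls whose radii satisfy\\ $\sum r_j^{n-2}\leq C_0\ep^{-1}\n{g}_{L^1}+\eta$;
\item $\n{z}_{L^2}^2+[z]_\Gamma\leq C_0\n{g}_{L^1}+\eta$;
\item $d|z|\leq C_0\ep$ in $\Omega$, and $\jb{x}^\gamma|z(x)|\leq\eta$ whenever $\dist(x,O)\geq\eta$.
\end{enumerate}
\end{lemm}
\begin{proof}
The construction depends on a spacing $\delta$, and all limits are taken as $\delta\to0$. Constants $C$ depend only on $\Omega$. Constants $C'$ may depend on all the given objects, but not on $\delta$.

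\emph{Step 1. The controls.}
Let $N$ be the codimension of $(I-L_u)X$, and let $r>0$. By a partition of unity, $\cT(O)$ is spanned by fields each supported in a surface ball of radius at most $r$ contained in $O$. Among them, we choose $N$ whose images under $\cP$ span a complement of $(I-L_u)X$. Let $E$ be their span, and take $r$ so small that $Nr^{n-2}\leq\eta/2$. The operator
\[
\mathcal A(v,e):=v-L_uv-\cP[e]
\]
from $X\times E$ to $X$ is onto and has finite-dimensional kernel. Hence it has a bounded right inverse.

\emph{Step 2. The array of patches.}
Let $\{\xi_j\}$ be a maximal $2\delta$-separated subset of $\supp g$. The balls $B_j:=B(\xi_j,\delta)$ are disjoint. Partition $\supp g$ into Borel sets $Q_j\subset B(\xi_j,2\delta)$, of surface measure $|Q_j|$, and discard the indices with $|Q_j|g(\xi_j)=0$. Choose $\ell_j>0$ and orthogonal matrices $R_j$ such that
\[
R_je_n=\nu(\xi_j),\qquad\ell_j^{n-2}R_j\beta=|Q_j|g(\xi_j).
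\]
Then $\ell_j^{n-2}\leq C'\delta^{n-1}$, so that $\max_j\ell_j=o(\delta)$. By \eqref{eq:gain},
\begin{equation}\label{eq:sum}
\ep\sum_j\ell_j^{n-2}\leq(1-c_0\ep^2)\n{g}_{L^1}+o(1).
\end{equation}
Let $b_j$ and $w_j$ be the corresponding patches and flows. We split
\[
\sum_jw_j-\cP[g]=\wn+\wf,\qquad\wn:=\sum_j\mathbf 1_{B_j}w_j.
\]

We use \eqref{eq:w} and compare the sum with an integral over the disjoint surface balls $\pO\cap B(\xi_j,\delta/2)$. This gives
\begin{equation}\label{eq:tails}
\sum_j\mathbf 1_{B_j^c}(x)|w_j(x)|\leq C'\sum_{|x-\xi_j|\geq\delta}\frac{\delta^{n-1}(d(x)+\delta)}{|x-\xi_j|^n}\leq C'\jb{x}^{1-n}.
\end{equation}
Call a family of functions \emph{negligible} if it is bounded by $C'\jb{x}^{1-n}$ and tends to $0$ uniformly on $\{\dist(x,O)\geq\tau\}$ for every $\tau>0$. On such a set, \eqref{eq:far} shows that $\sum_jw_j$ differs by $o(1)$ from $\sum_j|Q_j|K(x,\xi_j)g(\xi_j)$. This is a Riemann sum for \eqref{eq:P}. Thus $\wf$ is negligible.

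For the near part, \eqref{eq:w} gives
\[
\n{w_j}_{L^2}^2\leq C\ep^2\ell_j^{n-2},\qquad
\n{w_j}_{L^1(\Omega\cap B_j)}\leq C\ep\ell_j^{n-2}\delta,
\]
and $\int_\Omega|x-y|^{1-n}|w_j(y)|\,dy\leq C\ep$. In particular,
\begin{equation}\label{eq:near}
\n{\wn}_{L^2}^2\leq C\ep\n{g}_{L^1}+o(1),\qquad\n{\wn}_{L^1}\to0.
\end{equation}
Consider the potential
\[
\rho(x):=\int_\Omega|x-y|^{1-n}|\wn(y)|\,dy.
\]
At most $C$ indices satisfy $|x-\xi_j|\leq2\delta$, and each of them contributes at most $C\ep$. The other indices contribute at most
\[
C'\sum_{|x-\xi_j|>2\delta}\delta^n|x-\xi_j|^{1-n}\leq C'\delta\log(1/\delta)\jb{x}^{1-n}.
\]
So $\rho$ is negligible.

Let $B:=L_{\wn}$. On the balls of the first group, $\jb{x}$ and $\jb{y}$ are comparable. The same splitting therefore shows that
\begin{equation}\label{eq:B}
\n{B}_{X\to X}\leq C\ep+o(1)\leq\tfrac12,\qquad|Bv|\leq C\n{v}_X\,\rho.
\end{equation}
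Here we have decreased $\ep_*$, depending only on $\Omega$.

\emph{Step 3. Correction to an exact solution.}
By \eqref{eq:B}, there is $v_0\in X$ with $\n{v_0}_X\leq C'$ and
\[
v_0=\cG[\wn\odot(u+\wf+v_0)].
\]
Since $|v_0|\leq C'\rho$, the field $h:=\wf+v_0$ is negligible. We look for
\[
z=\wn+h+v,\qquad\widetilde g=\sum_jb_j+e,\qquad(v,e)\in X\times E.
\]
Note that $z=\sum_jw_j-\cP[g]+v_0+v$ belongs to $X$. The field $u+z$ solves \eqref{eq:int} with the datum $a+\widetilde g$ if and only if
\[
z=\cP[\widetilde g-g]+\cG[u\odot z+z\otimes z].
\]
We subtract the equations for $w_j$ and $v_0$, and use $\wn\otimes\wn=\sum_j\mathbf 1_{B_j}w_j\otimes w_j$. The condition becomes
\begin{equation}\label{eq:v}
\mathcal A(v,e)-Bv-L_hv=\cG[H]+\cG[v\otimes v],
\end{equation}
where
\[
H:=u\odot h+h\otimes h-\sum_j\mathbf 1_{B_j^c}w_j\otimes w_j.
\]
By \eqref{eq:tails}, the last sum is bounded by $C'\jb{x}^{1-n}\max_j\mathbf 1_{B_j^c}|w_j|$, and this maximum is negligible. Lemma \ref{lemm:basic} (2) and \eqref{eq:B} now give
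\[
\n{H}_Y+\n{L_h}_{X\to X}+\n{L_uB}_{X\to X}\to0.
\]

The operator $B$ itself is not small compared with the right inverse of $\mathcal A$. However, for $v=(I-B)^{-1}v'$ we have
\[
\mathcal A(v,e)-Bv=\mathcal A(v',e)-L_uB(I-B)^{-1}v'.
\]
By (C), the left side of \eqref{eq:v} therefore has right inverses bounded uniformly in small $\delta$. Again by (C), equation \eqref{eq:v} has a solution with $(v,e)\to0$. Thus $u+z$ is a classical solution with the datum $a+\widetilde g$.

Let $\widetilde O$ be the union of the surface balls $\pO\cap B(\xi_j,2\ell_j)$ and those chosen in Step 1. For small $\delta$, it is contained in $O$. Since $L_{u+z}=L_u+B+L_h+L_v$ and $\n{L_v}\to0$, the operator $(v',e')\mapsto v'-L_{u+z}v'-\cP[e']$ on $X\times E$ is still onto. Hence $(u+z,\widetilde g,\widetilde O)$ is a slipping solution.

\emph{Step 4. The estimates.}
For small $\delta$, (a) and (b) follow from \eqref{eq:mass} and \eqref{eq:sum}.

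Because $h$ is negligible and $1<\gamma<n-1$, we have $\jb{x}^\gamma|h+v|\to0$ uniformly on $\{\dist(x,O)\geq\eta\}$, and $d|h+v|\to0$ uniformly in $\Omega$. The field $\wn$ vanishes on the first set, and $d|\wn|\leq C\ep$ by \eqref{eq:w}. This proves (d).

Since $h+v\to0$ in $L^2$, the $L^2$ bound in (c) follows from \eqref{eq:near}. Next, \eqref{eq:w}, \eqref{eq:sum} and \eqref{eq:G} give
\[
\sum_j[w_j]_\Gamma+[\cP[g]]_\Gamma\leq C\n{g}_{L^1}+o(1),
\]
and clearly $[v]_\Gamma\to0$. Finally, $|\xi+t\nu-y|\geq|d(y)-t|$ implies
\[
\int_\Gamma|\xi+t\nu-y|^{1-n}dS(\xi)\leq C'|d(y)-t|^{-1/6}.
\]
By H\"older's inequality and \eqref{eq:near}, we get $[v_0]_\Gamma\leq C'[\rho]_\Gamma\leq C'\n{\wn}_{L^{3/2}}\to0$. This proves (c).
\end{proof}

\begin{lemm}\label{lemm:start}
Let $a$ be admissible. There is $\delta_0>0$ such that, for every $F\in C_c^\infty(\bO)$ with $\n{F}_Y\leq\delta_0$, there are infinitely many slipping solutions with distinct velocities.
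\end{lemm}
\begin{proof}
By solving the Neumann problem, we find a harmonic gradient $u_*\in C^\infty(\bO)$ with $u_*\cdot\nu=a\cdot\nu$ and $|u_*|\leq C\jb{x}^{1-n}$. It solves the unforced equations with the pressure $-|u_*|^2/2$. Its slip $g_*:=u_*|_{\pO}-a$ is tangential.

By Lemma \ref{lemm:pot}, there is a finite-dimensional space $E\subset\cT(\pO)$ such that $\mathcal A(v,e)=v-L_{u_*}v-\cP[e]$ has a bounded right inverse. Let $\chi\in C_c^\infty(\R^n;[0,1])$ be equal to $1$ on a large ball. By Lemma \ref{lemm:basic} (3), we can make $\n{\cP[(\chi-1)g_*]}_X$ as small as we like. Fix $g'\in\cT(\pO)\setminus E$. For small $\delta_0$ and $|\lambda|$, (C) gives a small solution of
\[
\mathcal A(v,e)=\cP[(\chi-1)g_*+\lambda g']-\cG[F]+\cG[v\otimes v].
\]
Then $u_*+v$ is a classical solution with the datum $a+g$, where $g=\chi g_*+\lambda g'+e$. By (C), it is controllable from every bounded open set containing the supports of $g$ and of the elements of $E$. Since $g'\notin E$, different values of $\lambda$ give different boundary values.
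\end{proof}

We can now run the iteration.

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $(u_0,g_0,O_0)$ be given by Lemma \ref{lemm:start}, and let $\Gamma$ be a compact neighborhood of $\overline{O_0}$ in $\pO$. Fix $0<\ep_0\leq\ep_*$, and put
\[
\ep_i:=\ep_0(i+1)^{-1/4},\qquad
M_i:=(1+\n{g_0}_{L^1})\prod_{m<i}\Big(1-\frac{c_0}2\ep_m^2\Big).
\]
Then $M_i\leq Ce^{-c\sqrt i}$. We apply Lemma \ref{lemm:step} successively with the parameters $\ep_i$ and $\eta_i$, and obtain slipping solutions $(u_i,g_i,O_i)$. Write $z_i:=u_{i+1}-u_i$.

The numbers $\eta_i$ are chosen inductively. We always require $\eta_i\leq c_0\ep_i^2M_i/4$. Since $z_i$ is bounded, there is $t_i\in(0,\eta_i/2)$ such that $d|z_i|\leq\eta_i$ where $d\leq t_i$. We also require $\eta_{i+1}\leq t_i$.

By (a) and induction, $\n{g_i}_{L^1}\leq M_i$. By (c),
\begin{equation}\label{eq:conv}
\sum_i\big(\n{z_i}_{L^2}+[z_i]_\Gamma\big)<\infty.
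\end{equation}
Hence $u_i$ converges in $L^2$ to a field $u$. Each $u_i$ satisfies \eqref{eq:vw} with the datum $a+g_i$, and $g_i\to0$ in $L^1$. So $u$ is a very weak solution with the datum $a$.

Let $\Sigma:=\bigcap_i\overline{O_i}$. Since $M_i/\ep_i\to0$, (b) gives $\mathcal H^{n-2}(\Sigma)=0$. The compact sets $\overline{O_i}$ decrease. Therefore each compact subset of $\bO\setminus\Sigma$ stays at a fixed positive distance from $O_i$ for all large $i$. Near such a set, $u_i$ converges uniformly by (d), and its boundary value is $a$. Now (S3) gives (i).

For every $i$, we have
\[
\limsup_{t\downarrow0}\int_\Gamma|u(\xi+t\nu)-a(\xi)|\,dS\leq[u-u_i]_\Gamma+\n{g_i}_{L^1}.
\]
The right side tends to $0$ by \eqref{eq:conv}. Together with (i), this proves (ii).

By (d) and the choice of $t_i$, we have $d|z_i|\leq\eta_i$ unless $t_i<d<\eta_i$, and $d|z_i|\leq C_0\ep_i$ in any case. The intervals $(t_i,\eta_i)$ are disjoint. Hence
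\begin{equation}\label{eq:crit}
\sup_\Omega d\,|u-u_i|\leq C_0\ep_i+2\eta_i.
\end{equation}
As $u_i\in X$ and the right side tends to $0$, we obtain (iii).

Let $\Omega=\R^n_+$. By (d), $|u_i(x)|\leq C|x|^{-\gamma}$ for large $|x|$, uniformly in $i$. We may thus pass to the limit in \eqref{eq:int} and obtain $u=\cP[a]+\cG[u\otimes u-F]$ in $\Omega$. The tensor $u\otimes u$ is the sum of a compactly supported element of $L^1$ and an element of $Y$. So \eqref{eq:G} and Lemma \ref{lemm:basic} (1) give (iv).

Finally, take any finite number of distinct initial flows $u_0$. If $\ep_0$ and $\eta_0$ are small enough, \eqref{eq:crit} with $i=0$ shows that the limits are distinct. Hence there are infinitely many solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
In the preceding proof, $u_{i+1}$ is a classical solution with the datum $a+g_{i+1}$. We have $\n{g_{i+1}}_{L^1}\leq M_{i+1}$, and the radii of the balls forming $O_{i+1}$ satisfy $\sum r_j^{n-2}\leq C_0M_i/\ep_i+\eta_i$. It suffices to take $i$ large.
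\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
With $\ep_i$ as above, write $h=\sum_{i\geq0}h_i$ in $L^1$, where $h_i\in\cT(\pO)$ and
\[
\n{h_{i+1}}_{L^1}\leq\frac{c_0}4\ep_i^2\prod_{m<i}\Big(1-\frac{c_0}2\ep_m^2\Big).
\]
We repeat the iteration, using the target datum $a+h_0+\dots+h_i$ at the $i$th step. That is, before this step we subtract $h_i$ from the slip and enlarge $O_i$ so that it contains $\supp h_i$. The bound $\n{g_i}_{L^1}\leq M_i$ persists. By (c) and (d), $u_i$ converges in $L^2$ and locally uniformly in $\Omega$, and its boundary values converge to $a+h$ in $L^1$. The limit satisfies \eqref{eq:vw} and is smooth in $\Omega$ by (S3). Estimate \eqref{eq:crit} is unchanged, and it again gives infinitely many solutions.
\end{proof}

\end{document}
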